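\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Xb}{\overline X}
\newcommand{\Yb}{\overline Y}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\Db}{\overline D}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Oh}{\widehat{\mathcal O}}
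\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\BdR}{{B_{\mathrm{dR}}}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR},\log}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The $p$-adic Riemann--Hilbert functor and monodromy]{The $p$-adic Riemann--Hilbert functor preserves monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Fontaine's comparison isomorphism identifies the geometric monodromy group of a de Rham $p$-adic local system on a smooth algebraic variety with the differential Galois group of its connection. This is a $p$-adic counterpart of Schlesinger's density theorem. It yields the de Rham comparison theorem for relative completions of fundamental groups, with no assumption on the reduction. We also show that the Hodge bundles of a geometrically semisimple de Rham local system are those of a polarizable complex variation of Hodge structure with the same monodromy group. For cohomologically rigid local systems on projective varieties, we prove the Hodge-theoretic assertion of a conjecture of Diao--Lan--Liu--Zhu. The proofs rest on a maximum principle for line bundles on infinite coverings of a $p$-adic curve.
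\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A linear differential equation on a smooth complex variety determines two algebraic groups: its differential Galois group and the Zariski closure of its monodromy. Schlesinger's density theorem says that they coincide when the singularities are regular; see \cite{DeligneEDR}. Passing to the limit, one obtains the comparison between the Betti and de Rham fundamental groups. Its best known instances concern the unipotent completion and, more generally, the completions relative to a local system studied by Hain \cite{Hain}.

This paper establishes the $p$-adic form of these results. Let $K$ be a finite extension of $\Qp$ with absolute Galois group $\Gamma_K$. Let $X$ be a smooth geometrically connected variety over $K$, let $x\in X(K)$, and put $\pi=\pi_1^{\et}(X_\Kb,x)$. To a de Rham $\Qp$-local system $\bL$ on $X$, Diao--Lan--Liu--Zhu \cite{DLLZ} attach a filtered algebraic vector bundle $D(\bL)$ with regular integrable connection. At $x$ the two objects are related by Fontaine's isomorphism
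\[
c_\bL\colon \bL_x\otimes_{\Qp}\BdR\xrightarrow{\ \sim\ }D(\bL)_x\otimes_K\BdR .
\]
Write $G(\bL)\subseteq\GL(\bL_x)$ for the Zariski closure of the image of $\pi$. Write $H(\bL)\subseteq\GL(D(\bL)_x)$ for the differential Galois group, that is, the Tannaka group of the category $\langle D(\bL)\rangle$ of connections generated by $D(\bL)$. The non-abelian de Rham comparison problem asks whether these two groups, and the completions of the fundamental group relative to them, become isomorphic over $\BdR$.

For unipotent completions this is known by work of Vologodsky, Olsson, Andreatta--Iovita--Kim and D\'eglise--Nizio\l{} \cite{Vologodsky,Olsson,AIK,DN}. Olsson \cite{Olsson} treated relative completions for crystalline local systems on varieties with good reduction, under hypotheses on the monodromy; see also \cite{Pridham}, and \cite{CZ} for their use in the Chabauty--Kim method. For local systems coming from algebraic families one has complex Hodge theory and motivic methods \cite{Jacobsen}, and the standard local systems on Shimura varieties are treated in \cite[Theorem~1.5]{DLLZ}. In general, Petrov \cite{Petrov} proved that the finite-dimensional Galois representations in the coordinate ring of the pro-algebraic completion of $\pi$ are de Rham. What remains is to identify their de Rham realization with a Tannaka group of connections. Our first two results do this.

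\begin{introthm}\label{thm:main}
For every de Rham local system $\bL$ on $X$, the isomorphism $c_\bL$ carries $G(\bL)_\BdR$ onto $H(\bL)_\BdR$. In particular, $\bL$ is geometrically semisimple if and only if the connection $D(\bL)$ is semisimple.
\end{introthm}

The comparison theorem for cohomology only shows that the two groups have the same invariant tensors. It leaves open, for instance, that $G(\bL)=\SL_2$ while $H(\bL)$ is a Borel subgroup. Nor is Theorem~\ref{thm:main} a local statement. On the closed unit disc, the Kummer extension of $\Qp$ by $\Qp(1)$ defined by $1+p^2z$ has infinite geometric monodromy, but its connection is trivial because $\log(1+p^2z)$ converges.

Let $\cT_{\et}(\bL)$ be the category of continuous finite-dimensional $\Qp$-representations of $\pi$ whose composition factors are algebraic representations of $G(\bL)$. Let $\cT_\dR(\bL)$ be the category of integrable connections on $X$ whose composition factors lie in $\langle D(\bL)\rangle$. Their Tannaka groups at $x$ are the \emph{relative completions} $\cG_{\et}(\bL)$ and $\cG_\dR(\bL)$.

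\begin{introthm}\label{thm:completion}
For every de Rham local system $\bL$ on $X$, there is a canonical $\Gamma_K$-equivariant isomorphism of affine group schemes
\[
\cG_{\et}(\bL)\times_{\Qp}\BdR\cong\cG_\dR(\bL)\times_K\BdR .
\]
\end{introthm}

The remaining results concern the Hodge filtration. Fix an isomorphism $\iota\colon\Kb\to\mathbb C$, and write $\iota$ also for base change along it. For local systems over number fields which are geometric in the sense of Fontaine--Mazur, \cite[Conjecture~1.4]{DLLZ} makes two predictions. The first is that $\iota D(\bL)$ corresponds to $\iota\bL$ under the classical Riemann--Hilbert correspondence. The second is that $\iota D(\bL)$, with its filtration, is a complex variation of Hodge structure. Theorem~\ref{thm:main} proves what the first prediction says about monodromy groups. The next theorem proves what the second says about Hodge bundles.

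\begin{introthm}\label{thm:hodge}
Let $X$ be quasi-projective, and let $\bL$ be de Rham and geometrically semisimple, of rank $r$. Then the graded Higgs bundle $\iota\gr D(\bL)$ is the system of Hodge bundles of a polarizable complex variation of Hodge structure $\bV$ on $\iota X$. The Zariski closure of the monodromy of $\bV$ is conjugate in $\GL_r(\mathbb C)$ to $\iota G(\bL)$.
\end{introthm}

In the rigid case we can also identify the connection of $\bV$. If $\bL$ has coefficients in a finite extension $F\subset\Kb$ of $\Qp$, put $D_F(\bL)=D(\bL)\otimes_{F\otimes_{\Qp}K}\Kb$. Call a local system or connection on a projective variety \emph{cohomologically rigid} if it is irreducible, its determinant has finite order, and its trace-free endomorphisms have vanishing $H^1$.

\begin{introthm}\label{thm:rigid}
Let $X$ be projective. Every cohomologically rigid $\Kb$-local system on $X_\Kb$ has a de Rham model $\bL$ over a finite extension of $K$, and $\bL\mapsto D_F(\bL)$ induces a bijection between the isomorphism classes of cohomologically rigid local systems and of cohomologically rigid connections on $X_\Kb$. For every such model, the filtered connection $\iota D_F(\bL)$ is a polarizable complex variation of Hodge structure.
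\end{introthm}

Esnault--Groechenig \cite{EGActa} relate rigid connections to crystalline local systems at almost all primes. Theorem~\ref{thm:rigid} holds at every prime, including those of bad reduction.

\subsection{Outline of the proofs}

In complex Hodge theory, the curvature of the Hodge metric forces the kernel of the Higgs field to be seminegative. We have no polarization, and use instead the $\Zp$-lattice in $\bL$. A line bundle $N$ in the kernel of the Higgs field on a curve maps to $\bL\otimes\Oh$. On the infinite covering which trivializes the lattice, this map is a tuple of sections of $N^{-1}$. In Section~\ref{sec:maximum} we show that a section of a degree zero line bundle on such a covering vanishes identically once it vanishes at one point. It follows that $\deg N\le0$, and that in case of equality $N$ defines a line which is stable under monodromy.

Section~\ref{sec:higgs} applies this to subconnections of rank one and to determinants of Higgs subsheaves. Chevalley's theorem then gives Theorem~\ref{thm:main}. For Theorem~\ref{thm:completion} we kill extension classes by means of Petrov's embedding theorem. For Theorems~\ref{thm:hodge} and~\ref{thm:rigid} we use complex non-abelian Hodge theory.

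The maximum principle has several precursors. For the trivial line bundle, Petrov \cite{Petrov} showed that a nonzero section killed by the Higgs field has no zeros. Deninger--Werner \cite{DW,DWTannaka} studied vector bundles with zero Higgs field and their Tannaka groups, and Lemma~\ref{lem:modp} is in substance theirs. On proper curves, the semistability of Higgs bundles coming from representations is due to Faltings and Xu \cite{Faltings,Xu}. Sheng--Zuo \cite{SZ} related Higgs subbundles to subrepresentations in a crystalline setting.

\subsection{Outlook: the conjecture of Diao--Lan--Liu--Zhu}

For geometrically semisimple $\bL$ there are now three complex local systems on $\iota X$: the local system $\iota\bL$, the solutions of $\iota D(\bL)$, and $\bV$. We prove that they have the same algebraic monodromy group, and that the last two agree in the situation of Theorem~\ref{thm:rigid}. Over number fields all three are expected to be isomorphic. We do not prove this, and \cite[Conjecture~1.4]{DLLZ} itself remains open. We also do not treat the higher homotopy groups considered in \cite{Olsson,Pridham}.

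\section{Riemann--Hilbert and Tannakian preliminaries}
\label{sec:preliminaries}

A local system on $X$ is a continuous finite-dimensional $\Qp$-representation of $\pi_1^{\et}(X,x)=\pi\rtimes\Gamma_K$, so it admits a lattice. We fix a basis of $\Zp(1)$. When an assertion concerns only objects over $\Kb$ or $\Cp$, we freely replace $K$ by a finite extension. Varieties over $K$ are identified with their analytifications when period sheaves occur.

\subsection{The $p$-adic Riemann--Hilbert functor}

We use the following results.

\begin{itemize}
\item[(R1)] \cite[Theorem~3.9]{LZ}, \cite[Theorem~1.1]{DLLZ}. A local system is de Rham if and only if its stalk at $x$ is. On de Rham local systems, $D$ is a tensor functor to filtered connections satisfying Griffiths transversality, and it commutes with pullback. In particular $D(\bL)_y=D_\dR(\bL_y)$ for $y\in X(K)$. Hence $D$ and $\gr D$ are exact, and the Hodge--Tate decomposition is an isomorphism of tensor functors
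\[
h_y\colon\gr D(\bL)_y\otimes_K\Cp\xrightarrow{\ \sim\ }\bL_y\otimes_{\Qp}\Cp .
\]
\item[(R2)] \cite[Theorem~1.1]{DLLZ}. For de Rham $\bL$ there are isomorphisms, natural in $\bL$,
\[
H^i_{\et}(X_\Kb,\bL)\otimes_{\Qp}\BdR\cong H^i_\dR(X,D(\bL))\otimes_K\BdR .
\]
\item[(R3)] \cite[Theorem~1.7]{DLLZ}. Let $\Xb$ be a smooth projective compactification of $X$ with strict normal crossings boundary; we call it a \emph{good compactification}. A de Rham local system $\bL$ extends uniquely to the Kummer \'etale site of $\Xb$ \cite[Corollary~6.3.4]{DLLZlog}. If $\mu$ is the projection from the pro-Kummer \'etale site to the analytic site, then
\[
\Db(\bL)=\mu_*(\widehat\bL\otimes\OB)
\]
is a filtered logarithmic connection extending $D(\bL)$. Its associated graded $\cE(\bL)$ is a vector bundle with logarithmic Higgs field $\theta$. Put $\cK(\bL)=\ker\theta$. The Hodge--Tate comparison in degree zero gives
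\[
\dim_KH^0(\Xb,\cK(\bL))=\dim_{\Qp}\bL_x^\pi .
\]
\item[(R4)] \cite[Theorem~3.2.12]{DLLZ}. On de Rham local systems with unipotent geometric monodromy along the boundary, $\Db$ is a tensor functor to filtered logarithmic connections with nilpotent residues. Local monodromy is always quasi-unipotent. So on a suitable finite \'etale Galois cover it is unipotent along the boundary of every good compactification; see \cite[\S2]{Petrov}.
\item[(R5)] \cite[Theorems~1 and~3]{Petrov}. A geometrically irreducible $\Kb$-local system on $X$ is de Rham after a twist by a character of $\Gamma_K$. Every local system on $X$ embeds, after restriction to $X_\Kb$, into a de Rham local system.
\end{itemize}

The last assertion is stated in \cite{Petrov} with coefficients in $\Kb$. The version over $\Qp$ follows by descending to a finite extension and restricting scalars.

\begin{lem}\label{lem:beta}
In the situation of \textup{(R3)}, there is an $\Oh$-linear map
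\[
\beta\colon\cK(\bL)\otimes_\cO\Oh\to\widehat\bL\otimes\Oh
\]
on the pro-Kummer \'etale site of $\Xb_\Cp$ whose fibre at any $y\in X(K)$ is induced by $h_y$.
\end{lem}

\begin{proof}
The filtration on $\Db(\bL)$ is induced from that of $\OB$. Left exactness of $\mu_*$ therefore gives maps
\[
\gr^i\Db(\bL)\to\mu_*(\widehat\bL\otimes\gr^i\OB)
\]
compatible with the Higgs fields. By the graded Poincar\'e lemma \cite[Corollary~2.4.2]{DLLZ}, the kernel of the Higgs field on $\gr^i\OB$ is $\Oh(i)$. Thus the part of $\cK(\bL)$ of degree $i$ maps $\cO$-linearly to $\mu_*(\widehat\bL\otimes\Oh(i))$. Pull back to $\Xb_\Cp$, trivialize the Tate twists, and sum over $i$. At $y$ the maps above are the maps $\gr^iD_\dR(\bL_y)\to\bL_y\otimes\Cp(i)$ which define $h_y$.
\end{proof}

\begin{lem}\label{lem:efface}
Every de Rham local system $\bW$ admits an injection $\bW\to\bW'$ into a de Rham local system such that
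\begin{itemize}
\item[(i)] the induced maps on $H^1_{\et}(X_\Kb,-)$ and on $H^1_\dR(X,D(-))$ are zero;
\item[(ii)] every $\pi$-composition factor of $\bW'_x$ is trivial or occurs in $\bW_x$.
\end{itemize}
\end{lem}

\begin{proof}
Recall that $H^1_{\et}(X_\Kb,\bW)=H^1(\pi,\bW_x)$. The space $Z$ of continuous cocycles $\pi\to\bW_x$ has finite dimension, since $\pi$ is topologically finitely generated. Let $\pi$ act on $U=\bW_x\oplus Z$ by
\[
\gamma(w,z)=(\gamma w+z(\gamma),z).
\]
Together with the natural action of $\Gamma_K$ on both summands, this makes $U$ a local system on $X$. The inclusion $\bW_x\to U$ is zero on $H^1(\pi,-)$, because a cocycle $z$ becomes the coboundary of $(0,z)$.

By (R5) there is a $\pi$-equivariant injection $U\to\bM_x$ with $\bM$ de Rham. The largest $\pi$-subrepresentation of $\bM_x$ with composition factors as in (ii) contains $U$ and is stable under $\Gamma_K$. We may therefore assume that it equals $\bM_x$.

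Let $\Phi\subseteq\Hom_\pi(\bW_x,\bM_x)$ be the space of maps which are zero on $H^1(\pi,-)$. It contains an injection. It is a $\Gamma_K$-subrepresentation of $\Hom(\bW_x,\bM_x)$, hence de Rham. Put $\bW'=\bM\otimes\Phi^\vee$. The components of the tautological map $\bW\to\bW'$ are elements of $\Phi$ which span it. So this map is injective and zero on $H^1(\pi,-)$. By (R2) it is also zero on $H^1_\dR$.
\end{proof}

\subsection{Twisted forms of the monodromy group}

Let $\bL$ be de Rham, and put $G=G(\bL)$ and $H=H(\bL)$. The Tannakian category $\langle\bL\rangle$ of local systems on $X$ generated by $\bL$ is the category of representations of an algebraic group $A$, in which $G$ is normal. Thus $G$ is the subgroup acting trivially on all geometrically constant objects of $\langle\bL\rangle$.

For a fibre functor $\omega$ on $\langle\bL\rangle$ over a finite extension $k$ of $\Qp$, put $A_\omega=\operatorname{Aut}^\otimes(\omega)$. Let $G_\omega\subseteq A_\omega$ be the subgroup acting trivially on $\omega(\bW)$ for all geometrically constant $\bW$. Any isomorphism between $\omega$ and the stalk functor over an extension field identifies $(A_\omega,G_\omega)$ with $(A,G)$. Such an isomorphism exists over $\Kb$.

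\begin{lem}\label{lem:embed}
Every representation of $G_\omega$ over $k$, respectively over $\Kb$, embeds into $\omega(\bW)$, respectively $\omega(\bW)_\Kb$, for some $\bW\in\langle\bL\rangle$.
\end{lem}

\begin{proof}
Every representation of a closed normal subgroup embeds into a representation of the ambient group \cite{BHM}. By restriction of scalars, every representation of $A_\Kb$ is a direct summand of some $\bW_x\otimes\Kb$. This proves the assertion over $\Kb$. If $R$ is defined over $k$, write an injection $R_\Kb\to\omega(\bW)_\Kb$ as a linear combination of equivariant maps $f_1,\dots,f_n$ defined over $k$. Then $(f_1,\dots,f_n)$ embeds $R$ into $\omega(\bW^{\oplus n})$.
\end{proof}

\begin{lem}\label{lem:invariants}
Let $\omega(\bW)=D(\bW)_x$.
\begin{itemize}
\item[(i)] The map $c_\bL$ carries $G_\BdR$ onto $(G_\omega)_\BdR$, and $H\subseteq G_\omega$.
\item[(ii)] $R^H=R^{G_\omega}$ for every representation $R$ of $G_\omega$ over $\Kb$.
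\item[(iii)] If $\dim H\geq\dim G$, then $H=G_\omega$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The maps $c_\bW$ form an isomorphism of fibre functors over $\BdR$. The tensor functor $D\colon\langle\bL\rangle\to\langle D(\bL)\rangle$ gives $H\subseteq A_\omega$. A geometrically constant local system is pulled back from $\operatorname{Spec}K$, so its connection is trivial. Hence $H\subseteq G_\omega$.

(ii) By Lemma~\ref{lem:embed} we may take $R=\omega(\bW)_\Kb$. Then $R^{G_\omega}\subseteq R^H$, and (R2) gives
\[
\dim R^H=\dim H^0_\dR(X,D(\bW))=\dim\bW_x^\pi=\dim R^{G_\omega}.
\]

(iii) Apply (ii) to the permutation representation on the finite set $G_\omega(\Kb)/H(\Kb)$.
\end{proof}

\section{Line bundles on infinite coverings}
\label{sec:maximum}

Let $\Yb$ be a smooth projective geometrically connected curve over $K$, and let $Y\subseteq\Yb$ be a dense open subset. We give $\Yb$ the log structure defined by $\Yb\setminus Y$.

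\subsection{A maximum principle}

\begin{lem}\label{lem:modp}
Let $M$ be a line bundle of degree zero on $\Yb$. There are $m\geq1$, a finite affinoid covering $\{U_a\}$ of $\Yb^{\an}$, and generators $e_a$ of $M^{\otimes m}|_{U_a}$ such that
\[
e_a/e_b\in1+p\cO^+(U_a\cap U_b).
\]
\end{lem}

\begin{proof}
Extend $M$ to a line bundle $\mathcal M$ on a regular projective model $\mathcal Y$ over $\cO_K$. The intersection form on the rational span of the components of the special fibre has kernel spanned by the fibre, and $\mathcal M$ has degree zero on the fibre. After taking a power and twisting by a vertical divisor, we may thus assume that $\mathcal M$ has degree zero on every component.

The line bundles on $\mathcal Y\otimes\cO_K/p$ with this property form a finite group. Indeed, on the reduced curve they are rational points of a group scheme of finite type over a finite field. Each square-zero thickening then contributes a quotient of a coherent cohomology group, which is finite. Hence a power of $\mathcal M$ is trivial modulo $p$. Lift a trivialization to the members of a finite affine covering of the $p$-adic completion of $\mathcal Y$, and pass to generic fibres.
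\end{proof}

Let $\Yt=\varprojlim\Yb_n$ be a tower of connected finite Kummer \'etale coverings of $\Yb_\Cp$, viewed as an object of the pro-Kummer \'etale site. A point $\tilde y\in\varprojlim\Yb_n(\Cp)$ above $y\in Y(K)$ defines, for every line bundle $M$ on $\Yb$, an evaluation map
\[
\operatorname{ev}_{\tilde y}\colon H^0(\Yt,M\otimes\Oh)\to M_y\otimes_K\Cp .
\]

\begin{prop}\label{prop:maximum}
The map $\operatorname{ev}_{\tilde y}$ is injective if $\deg M=0$, and zero if $\deg M<0$.
\end{prop}

\begin{proof}
Each $\Yb_n$ is proper, log smooth and connected. The primitive comparison theorem \cite[Theorem~6.2.1]{DLLZlog}, in degree zero and for the constant sheaf $\mathbb F_p$, says that $\cO_\Cp/p\to H^0(\Yb_n,\cO^+/p)$ is an almost isomorphism. Sections of $\cO^+/p$ on $\Yt$ are the colimit of those on the $\Yb_n$ \cite[\S5.1]{DLLZlog}. Therefore
\begin{equation}\label{eq:almost}
\cO_\Cp/p\to H^0(\Yt,\cO^+/p)\quad\text{is an almost isomorphism.}
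\end{equation}

Suppose that $\deg M=0$, and take $m$ and $e_a$ as in Lemma~\ref{lem:modp}. The $e_a$ generate an invertible $\Oh^+$-submodule $M^+$ of $M^{\otimes m}\otimes\Oh$. Their reductions glue to an isomorphism $M^+/p\cong\cO^+/p$.

Let $\tau\in H^0(\Yt,M^+)$ vanish at $\tilde y$. By \eqref{eq:almost}, the reduction of $p^{1/2}\tau$ modulo $p$ is a constant in $\cO_\Cp/p$. Evaluation at $\tilde y$ shows that this constant is zero. Since $M^+$ has no $p$-torsion, we get $\tau=p^{1/2}\tau'$, where $\tau'\in H^0(\Yt,M^+)$ again vanishes at $\tilde y$. Iterating, $\tau$ is divisible by every power of $p$. As $\Oh^+=\varprojlim\cO^+/p^n$, it follows that $\tau=0$.

Now let $\sigma\in H^0(\Yt,M\otimes\Oh)$ vanish at $\tilde y$. Since $\Yt$ is quasi-compact, $p^j\sigma^m$ is a section of $M^+$ for large $j$. Thus $\sigma^m=0$. The sheaf $\Oh$ is reduced, because its sections on a basis of the site are perfectoid algebras \cite[\S\S5.3--5.4]{DLLZlog}. Hence $\sigma=0$.

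Finally, suppose that $\deg M=-d<0$. After enlarging $K$, choose $y'\in Y(K)$ different from $y$. The image of any section under $M\to M(dy')$ vanishes at the points above $y'$, so it is zero by the first case. Since $M\to M(dy')$ is an isomorphism near $y$, the section vanishes at $\tilde y$.
\end{proof}

\subsection{Seminegativity of the kernel of the Higgs field}

Let $\Xb$ be a good compactification of $X$, and let $\bL$ be de Rham. Let $g\colon\Yb\to\Xb$ be a morphism with $g^{-1}(X)=Y$, and let $y\in Y(K)$.

\begin{thm}\label{thm:negative}
Let $N$ be a line bundle on $\Yb$, and let $u\colon N\to g^*\cK(\bL)$ be a map such that the image $\ell$ of the fibre $N_y$ in $\cE(\bL)_{g(y)}$ is nonzero. Then $\deg N\leq0$. If $\deg N=0$, then the line
\[
h_{g(y)}(\ell\otimes\Cp)\subseteq\bL_{g(y)}\otimes\Cp
\]
is stable under $\pi_1^{\et}(Y_\Kb,y)$.
\end{thm}

\begin{proof}
Put $V=\bL_{g(y)}\otimes\Cp$, and let $\Pi$ be the image of $\pi_1^{\et}(Y_\Kb,y)$ in $\GL(\bL_{g(y)})$. The actions of $\Pi$ on a lattice modulo $p^n$ define a tower of pointed connected Galois coverings of $Y_\Cp$. Their smooth compactifications are Kummer \'etale over $\Yb_\Cp$. We obtain a tower $\Yt$ with group $\Pi$ and a point $\tilde y$ above $y$, and $g^*\widehat\bL$ is constant on $\Yt$.

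Put $S=H^0(\Yt,N^{-1}\otimes\Oh)$, a $\Cp$-vector space with a linear action of $\Pi$. Compose $u$ with the pullback of the map $\beta$ of Lemma~\ref{lem:beta}. This gives a section of $g^*\widehat\bL\otimes N^{-1}\otimes\Oh$ on $\Yb_\Cp$, and hence an element
\[
s\in(V\otimes_\Cp S)^\Pi .
\]
Its value at $\tilde y$ is a map $N_y\otimes\Cp\to V$ with image $h_{g(y)}(\ell\otimes\Cp)\neq0$. Thus $\operatorname{ev}_{\tilde y}$ is nonzero on $S$, and Proposition~\ref{prop:maximum} gives $\deg N\leq0$.

If $\deg N=0$, the same proposition gives $\dim S=1$. Then $s=v\otimes\sigma$, where $v$ spans $h_{g(y)}(\ell\otimes\Cp)$. Since $\Pi$ fixes $s$ and acts on $\sigma$ by a character, it preserves the line $\Cp v$.
\end{proof}

We record a consequence for families which need not be algebraic. Its analogue for compact complex manifolds is false: for the twistor family of two-dimensional tori over $\mathbb P^1$, the bundle in question is $\cO(-2)$.

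\begin{cor}\label{cor:nef}
Let $X$ be projective, and let $f\colon Z\to X^{\an}$ be a smooth proper morphism of rigid analytic spaces of pure relative dimension $n$. Then $f_*\Omega^n_{Z/X^{\an}}$ is nef.
\end{cor}

\begin{proof}
The sheaf $R^nf_*\Zp$ is a de Rham local system, and its filtered connection is the Gauss--Manin connection with its Hodge filtration. This is \cite[Theorem~8.8]{Scholze} together with \cite[Corollary~6.3.5]{DLLZlog}, in the form given in \cite[Lemma~5.1]{BW}. Finite \'etale coverings of $X^{\an}$ are algebraic, so we get a de Rham local system $\bL$ on $X$ with
\[
\Fil^nD(\bL)=f_*\Omega^n_{Z/X^{\an}},\qquad\Fil^{n+1}D(\bL)=0 .
\]
The dual of $\Fil^nD(\bL)$ is $\gr^{-n}D(\bL^\vee)$. It is killed by $\theta$, since $\gr^{-n-1}D(\bL^\vee)=0$. By Theorem~\ref{thm:negative}, every line subbundle of its pullback to a smooth projective curve has degree at most zero.
\end{proof}

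\section{Subconnections and Higgs subsheaves}
\label{sec:higgs}

In this section $\Xb$ is a good compactification of $X$, and $\bL$ is de Rham with unipotent geometric monodromy along the boundary. Degrees are taken with respect to a fixed ample class.

\begin{lem}\label{lem:rankone}
Let $X$ be a curve. If $D(\bL)_\Kb$ has a subconnection of rank one, then $\bL_x\otimes\Cp$ contains a $\pi$-stable line.
\end{lem}

\begin{proof}
We may assume that the subconnection is defined over $K$. Its saturation $N\subseteq\Db(\bL)$ is a line subbundle stable under the logarithmic connection. The residues are nilpotent by (R4), so they vanish on $N$. Hence $\deg N=0$.

Let $i$ be maximal with $N\subseteq\Fil^i\Db(\bL)$. The map $u\colon N\to\gr^i\Db(\bL)$ is nonzero. Since $\nabla N\subseteq N\otimes\Omega^1_{\log}\subseteq\Fil^i\otimes\Omega^1_{\log}$, we have $\theta\circ u=0$. Apply Theorem~\ref{thm:negative} with $g$ the identity, at a point of $X$ where $u$ does not vanish, and transport the resulting line to $x$.
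\end{proof}

A logarithmic connection with nilpotent residues has vanishing Chern classes in rational cohomology \cite[Appendix~B]{EV}. So the same holds for $\cE=\cE(\bL)_\Kb$, and in particular $\deg\cE=0$.

\begin{prop}\label{prop:semistable}
Let $\cF\subseteq\cE$ be a nonzero $\theta$-invariant coherent subsheaf. Then $\deg\cF\leq0$. If $\deg\cF=0$, there is a point $y\in X(\Kb)$, near which $\cF$ is a subbundle, such that $h_y(\cF_y\otimes\Cp)$ is stable under $\pi_1^{\et}(X_\Kb,y)$.
\end{prop}

\begin{proof}
Let $s$ be the rank of $\cF$. By (R4) we have a map
\[
\det\cF=(\textstyle\bigwedge^s\cF)^{\vee\vee}\to\bigwedge^s\cE=\cE(\bigwedge^s\bL)_\Kb .
\]
Generically, the Higgs field acts on $\det\cF$ by the trace of $\theta|_\cF$. This trace is zero, because $\theta$ lowers the grading and is therefore nilpotent. Thus $\det\cF$ maps to $\cK(\bigwedge^s\bL)_\Kb$.

Let $\Yb\subseteq\Xb$ be a general complete intersection curve for a very ample multiple of the polarization, and put $Y=\Yb\cap X$. It meets the locus in $X$ where $\cF$ is a subbundle, say at $y$. The map $\pi_1^{\et}(Y_\Kb,y)\to\pi_1^{\et}(X_\Kb,y)$ is surjective by the Lefschetz theorem \cite[Part~II, \S5.1]{GM}. Apply Theorem~\ref{thm:negative} to $\bigwedge^s\bL$ and $N=\det\cF|_{\Yb}$. It gives $\deg\cF\leq0$. In case of equality, the top exterior power of $h_y(\cF_y\otimes\Cp)$ is a stable line, so the subspace itself is stable.
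\end{proof}

\begin{lem}\label{lem:sections}
The natural map
\[
\gr D_\dR\bigl(H^0(X_\Kb,\bL)\bigr)\to H^0(\Xb,\cK(\bL))
\]
is an isomorphism.
\end{lem}

\begin{proof}
The map is induced by the inclusion of the largest geometrically constant subsystem of $\bL$. It is injective, as one sees on the fibre at $x$. Both sides have dimension $\dim\bL_x^\pi$ by (R3).
\end{proof}

\begin{prop}\label{prop:polystable}
If $\bL$ is geometrically semisimple, then $(\cE,\theta)$ is a direct sum of graded Higgs bundles which are slope stable of degree zero.
\end{prop}

\begin{proof}
By (R4) and Lemma~\ref{lem:sections}, the algebra of Higgs endomorphisms of $\cE$ is the graded algebra
\[
\mathfrak a=\gr D_\dR(\End_\pi\bL_x)\otimes_K\Kb .
\]
For every $y\in X(\Kb)$, the map $h_y$ identifies $\mathfrak a\otimes\Cp$ with the commutant of geometric monodromy in $\End(\bL_y\otimes\Cp)$. Hence $\mathfrak a$ is a product of matrix algebras. The derivation defining its grading is inner, and is given by a semisimple element. Diagonalizing this element, we write $1=\sum e_j$ with primitive orthogonal idempotents $e_j$ of degree zero.

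The $e_j\cE$ are graded Higgs subbundles. Their degrees are nonpositive by Proposition~\ref{prop:semistable} and sum to zero, so they all vanish. Since $e_j$ remains primitive over $\Cp$, the representation $e_j(\bL_y\otimes\Cp)$ of $\pi_1^{\et}(X_\Kb,y)$ is irreducible for every $y$. By the second assertion of Proposition~\ref{prop:semistable}, every nonzero Higgs subsheaf of $e_j\cE$ of smaller rank has negative degree.
\end{proof}

\section{Proof of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With the notation of Lemma~\ref{lem:invariants}, we must show that $H=G_\omega$. This is clear if $X$ is a point.

Suppose first that $X$ is a curve and that $\bL$ has unipotent monodromy at infinity. The same then holds for every $\bW\in\langle\bL\rangle$. Let $\ell\subseteq\omega(\bW)_\Kb$ be an $H$-stable line, on which $H$ acts by a character $\chi$. We claim that $\chi$ extends to $(G_\omega)_\Kb$, and argue by induction on the rank of $\bW$.

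The line $\ell$ defines a subconnection of rank one in $D(\bW)_\Kb$. By Lemma~\ref{lem:rankone}, the group $G$ preserves a line in $\bW_x\otimes\Cp$. The space of invariants of the derived group $[G,G]$ in $\bW_x$ is therefore nonzero. Since $[G,G]$ is normal in $A$, this space defines a subsystem $\bW_1\subseteq\bW$. If $\ell$ is not contained in $\omega(\bW_1)_\Kb$, it embeds into $\omega(\bW/\bW_1)_\Kb$, and the induction hypothesis applies. Otherwise, note that $G_\omega$ acts on $\omega(\bW_1)_\Kb$ through a commutative quotient. Its composition factors are thus characters, and one of them restricts to $\chi$. This proves the claim.

Let $\tilde\chi$ be an extension of $\chi$. Lemma~\ref{lem:invariants}(ii), applied to $\omega(\bW)_\Kb\otimes\tilde\chi^{-1}$, shows that $\ell$ is stable under $G_\omega$. By Chevalley's theorem and Lemma~\ref{lem:embed}, we can choose $\bW$ and $\ell$ so that $H_\Kb$ is exactly the stabilizer of $\ell$ in $(G_\omega)_\Kb$. Hence $H=G_\omega$.

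Now let $X$ and $\bL$ be arbitrary. The dimensions of $G$ and $H$ do not depend on the base point, and do not change under finite extension of $K$. Apply the Lefschetz theorem to a dense affine open subset of $X$, and then apply (R4). We obtain a smooth curve $g\colon Y\to X$ such that the image of its geometric fundamental group has finite index, and $g^*\bL$ has unipotent monodromy at infinity. For compatible base points, $H(g^*\bL)\subseteq H(\bL)$ by (R1). Therefore
\[
\dim H(\bL)\geq\dim H(g^*\bL)=\dim G(g^*\bL)=\dim G(\bL),
\]
and Lemma~\ref{lem:invariants}(iii) gives $H=G_\omega$. The last assertion of the theorem holds because semisimplicity, on either side, means that the corresponding group is reductive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
Let $\mathcal S$ be the Tannakian category of de Rham local systems $\bW$ on $X$ with $\bW_x\in\cT_{\et}(\bL)$. For $\bW\in\mathcal S$, the kernel of $G(\bL\oplus\bW)\to G(\bL)$ is unipotent. By Theorem~\ref{thm:main}, so is the kernel of $H(\bL\oplus\bW)\to H(\bL)$. A normal unipotent subgroup acts trivially on simple representations. Hence $D(\bW)\in\cT_\dR(\bL)$.

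Let $\mathcal B\subseteq\cT_\dR(\bL)$ be the union of the categories $\langle D(\bW)\rangle$ for $\bW\in\mathcal S$. It is closed under direct sums, tensor products, duals and subquotients. By Theorem~\ref{thm:main} and Lemma~\ref{lem:embed}, each of its objects embeds into $D(\bW)$ for some $\bW\in\mathcal S$. We show that $\mathcal B$ is closed under extensions.

Consider an extension $0\to M_1\to M\to M_2\to0$ with $M_1,M_2\in\mathcal B$ and $M_2\neq0$. Let $M'\subseteq M\otimes M_2^\vee$ be the inverse image of the scalars in $M_2\otimes M_2^\vee$. Then $M$ is a quotient of $M'\otimes M_2$, and there is an exact sequence
\[
0\to M_1\otimes M_2^\vee\to M'\to\cO_X\to0 .
\]
Embed $M_1\otimes M_2^\vee$ into $D(\bW)$ with $\bW\in\mathcal S$, and choose $\bW\to\bW'$ as in Lemma~\ref{lem:efface}. Then $\bW'\in\mathcal S$, and the class of this extension vanishes in $H^1_\dR(X,D(\bW'))$. So $M'$ embeds into $D(\bW')\oplus\cO_X$, and $M\in\mathcal B$.

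It follows that $\mathcal B=\cT_\dR(\bL)$. The same argument, with the stalk functor in Lemma~\ref{lem:embed}, shows that $\cT_{\et}(\bL)$ is the union of the categories of representations of the groups $G(\bW)$. Thus
\[
\cG_{\et}(\bL)=\varprojlim_{\bW\in\mathcal S}G(\bW),\qquad
\cG_\dR(\bL)=\varprojlim_{\bW\in\mathcal S}H(\bW),
\]
where the transition maps are restrictions to direct summands. The isomorphisms of Theorem~\ref{thm:main} are induced by the maps $c_\bW$, which are functorial and $\Gamma_K$-equivariant. Their limit is the required isomorphism.
\end{proof}

For Theorem~\ref{thm:hodge} we need the correspondence of Simpson and Mochizuki \cite{Simpson90,Simpson92,Mochizuki}, in the following form. Let $(\cE,\theta)$ be a graded logarithmic Higgs bundle on a good compactification of a complex variety. Assume that its rational Chern classes vanish, and that it is a direct sum of slope stable graded Higgs bundles of degree zero. Then its restriction to the variety is the system of Hodge bundles of a polarizable complex variation of Hodge structure, whose Hodge metric is adapted to $\cE$. The latter means that the sections of $\cE$ near the boundary $z_1\cdots z_m=0$ are the holomorphic sections of norm $O(|z_1\cdots z_m|^{-\epsilon})$ for all $\epsilon>0$. The flat connection on the underlying smooth bundle is uniquely determined by $(\cE,\theta)$, and is compatible with direct sums, tensor products and duals.

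Under this correspondence, the global flat sections are the global sections of $\cE$ killed by $\theta$. Indeed, a nonzero section killed by $\theta$ spans a direct summand $(\cO,0)$, so it is flat. Conversely, the Hodge components of a flat section are flat by the theorem of the fixed part \cite[\S1]{DeligneFin}. They are then holomorphic, killed by $\theta$, and of constant norm, so they extend to sections of $\cE$.

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
After enlarging $K$, choose a geometrically connected finite \'etale Galois cover $X'\to X$ as in (R4), with group $\Delta$. Choose a $\Delta$-equivariant good compactification of $X'$. By Proposition~\ref{prop:polystable}, the correspondence above applies to $\iota\cE(\bL|_{X'})$. By uniqueness, the resulting flat connection is $\Delta$-equivariant. After averaging the polarization over $\Delta$, the variation descends to a polarizable variation $\bV$ on $\iota X$ with Hodge bundles $\iota\gr D(\bL)$.

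Consider the fibre functor $\omega(\bW)=\gr D(\bW)_x$ on $\langle\bL\rangle$. Both $\iota G_\omega$ and the algebraic monodromy group $G_\bV$ of $\bV$ are subgroups of $\GL(\iota\omega(\bL))$. The first is reductive by hypothesis. The second is reductive because polarizable variations are semisimple \cite[\S1]{DeligneFin}.

Let $\bW=\bL^{\otimes a}\otimes(\bL^\vee)^{\otimes b}$. By Lemma~\ref{lem:sections} and the preceding discussion, the flat sections of $\bV^{\otimes a}\otimes(\bV^\vee)^{\otimes b}$ on $\iota X'$ form the space $\iota\gr D_\dR(H^0(X'_\Kb,\bW))$. Taking $\Delta$-invariants and evaluating at $x$, we find
\[
(\iota\omega(\bW))^{G_\bV}=\iota\gr D_\dR(\bW_x^\pi)=(\iota\omega(\bW))^{\iota G_\omega}.
\]
A reductive subgroup of a general linear group is determined by its invariants in these tensor spaces \cite[Proposition~3.1]{DeligneHodge}. Hence $G_\bV=\iota G_\omega$. Finally, an isomorphism of fibre functors over $\Kb$ conjugates $G_\omega$ to $G(\bL)$.
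\end{proof}

The last proof counts rigid objects, as in \cite{EGInt,EGActa}. The fact that $D_F$ detects geometric isomorphism classes also appears in \cite{Adelic}. Theorem~\ref{thm:main} supplies the irreducibility which the count requires.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Fix $r,n\geq1$. Let $\mathcal R_{\et}$ and $\mathcal R_\dR$ be the sets of classes of cohomologically rigid local systems and connections on $X_\Kb$, of rank $r$ and with determinant of order dividing $n$. The analogous set of complex local systems on $\iota X$ is finite, since it consists of isolated points of a moduli space of finite type. It is in bijection with $\mathcal R_\dR$ by the classical Riemann--Hilbert correspondence. All its members are integral by \cite[Theorem~1.1]{EGInt}, so $\iota^{-1}$ also puts it in bijection with $\mathcal R_{\et}$. Thus $\mathcal R_{\et}$ and $\mathcal R_\dR$ are finite sets of the same size.

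An open subgroup of $\Gamma_K$ fixes a given element of $\mathcal R_{\et}$. By Schur's lemma it acts projectively on the stalk. This action lifts to $\SL_r$ on a smaller open subgroup, which gives a model over a finite extension of $K$; compare \cite[Theorem~4]{Simpson92}. By (R5), a twist $\bL$ of this model is de Rham.

Let $F$ be a coefficient field for $\bL$. The map $c_\bL$ is $F$-linear, so it induces
\[
\bL_x\otimes_F\BdR\cong D_F(\bL)_x\otimes_\Kb\BdR .
\]
Theorem~\ref{thm:main} shows that $D_F(\bL)$ is irreducible. Next, $D_F$ is a tensor functor on de Rham $F$-local systems. The naturality of (R2) gives
\[
\dim_FH^i_{\et}(X_\Kb,\bW)=\dim_\Kb H^i_\dR(X_\Kb,D_F(\bW))
\]
for every such $\bW$. Taking for $\bW$ the trace-free endomorphisms of $\bL$ and the $n$th power of its determinant, we get $D_F(\bL)\in\mathcal R_\dR$. Taking $\bW=\bL^\vee\otimes_F\bL'$ and $i=0$, we see that two models are geometrically isomorphic if and only if their connections are isomorphic. So $D_F$ induces an injection $\mathcal R_{\et}\to\mathcal R_\dR$, which must be a bijection.

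Put $E=\iota D_F(\bL)$. Being rigid, $E$ underlies a polarizable complex variation of Hodge structure \cite[Lemma~4.5]{Simpson92}, with some Hodge filtration $P^\bullet$. The Higgs bundle $\gr_PE$ is stable of degree zero, since $E$ is irreducible. The Higgs bundle $\gr_{\Fil}E$ is a direct summand of $\iota\cE(\bL)$, so it is semistable of degree zero by Proposition~\ref{prop:semistable}.

We compare the two filtrations as in \cite{SimpsonIter}. Shift $P^\bullet$ so that $\Fil^i\subseteq P^i$ for all $i$, but $\Fil^i\not\subseteq P^{i+1}$ for some $i$. The identity of $E$ then induces a nonzero map of Higgs bundles $\gr_{\Fil}E\to\gr_PE$. Its image has nonnegative degree by semistability of the source, and hence has full rank by stability of the target. The graded pieces of the two filtrations therefore have the same ranks. Since $\Fil^i\subseteq P^i$ are subbundles, $\Fil^i=P^i$ for all $i$.
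\end{proof}

\end{document}
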